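# The Riemann problem with arbitrary data for systems with a convex entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth $n\times n$ system of conservation laws with a strictly convex, coercive entropy has a self-similar entropy solution for every pair of Riemann states. We assume no smallness, strict hyperbolicity, genuine nonlinearity or growth condition on the flux. The result covers all symmetric systems and plane waves in strongly elliptic elastic solids with coercive energy. We also prove existence for the Riemann problem of ideal magnetohydrodynamics with arbitrary data. The solutions are limits of self-similar viscous profiles. Strong convergence follows from a Sard-type lemma, with no bound on the total variation.

## 1. Introduction

### 1.1 The problem

Let $\Omega\subset\mathbb R^n$ be open and convex, and let $F\in C^\infty(\Omega;\mathbb R^n)$. The Riemann problem is
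$$U_t+F(U)_x=0,\qquad U(0,x)=U_l\ \ (x<0),\qquad U(0,x)=U_r\ \ (x>0). \tag{1}$$
We use the following hypotheses.

- **(E1)** There are $\eta,q\in C^\infty(\Omega)$ with $Dq=D\eta\,DF$ and $D^2\eta>0$.
- **(E2)** $\eta(U)\to+\infty$ as $U$ tends to any point of $\partial\Omega$. This is void if $\Omega=\mathbb R^n$.
- **(E3)** $\eta(U)/|U|\to+\infty$ as $|U|\to\infty$ in $\Omega$.

A *fan* is a measurable map $U:\mathbb R\to\Omega$, equal to $U_l$ near $-\infty$ and to $U_r$ near $+\infty$, such that $U,F(U),\eta(U),q(U)$ are locally integrable. A *Riemann solution* is a fan satisfying, in distributions on $\mathbb R$,
$$\big(F(U)-yU\big)'+U=0,\qquad \big(q(U)-y\eta(U)\big)'+\eta(U)\le0. \tag{2}$$
The substitution $x=ty$ shows that $U(x/t)$ is then a weak solution of (1) with $\eta(U)_t+q(U)_x\le0$. Both $U$ and $\eta(U)$ attain their initial values with an $L^1$ error $O(t)$.

### 1.2 Previous results

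For strictly hyperbolic systems and **small data**, existence is due to Lax [La] and Liu [Li], and for general fluxes to Tzavaras [Tz] and Bianchini–Bressan [BB].

For **large data**, Dafermos [D] and Dafermos–DiPerna [DD] treated classes of $2\times2$ systems. The most general results that I know for arbitrary $n$ are Sever's. In [S1] he assumes a convex entropy, strict hyperbolicity and a strong form of genuine nonlinearity, with one degenerate field allowed under an extra assumption. In [S2] he weakens genuine nonlinearity but requires the shock speeds of different families to be separated.

**Without strict hyperbolicity**, the problem has been solved for particular classes of models, such as the elastic string [KK] and $2\times2$ systems with an umbilic point [SS, IMPT]. For ideal magnetohydrodynamics (MHD) there are wave-pattern analyses [Go] and exact numerical solvers [To, TY]. Takahashi and Yamada [TY] describe existence and uniqueness as an outstanding problem, and note that Lax's theorem does not give even local existence.

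The recent work [PSM] describes the structure of a given bounded Riemann solution of a strictly hyperbolic system. To my knowledge, existence for general systems with a convex entropy has remained open, even for $F=\nabla\psi$ on $\mathbb R^n$.

### 1.3 New results

**Theorem 1.** *Under (E1)–(E3), every pair $U_l,U_r\in\Omega$ has a Riemann solution.*

In particular, taking $\eta=|U|^2/2$, the Riemann problem for $U_t+(\nabla\psi(U))_x=0$ is solvable for every $\psi\in C^\infty(\mathbb R^n)$ and all data.

Without (E3), concentration can occur. The classical example is vacuum in the $p$-system with $p=v^{-\gamma}$, $\gamma>1$, where $v$ acquires a Dirac mass. The next theorem shows that concentration is the only obstruction.

**Theorem 2.** *Under (E1) and (E2), for all $U_l,U_r\in\Omega$ there are a fan $U$ and a finite, compactly supported $\mathbb R^n$-valued measure $m$, singular with respect to Lebesgue measure, such that*
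$$\big(F(U)-yU\big)'+U+m=0,\qquad \big(q(U)-y\eta(U)\big)'+\eta(U)+D\eta(V)\,m\le0\quad\text{for all }V\in\Omega. \tag{3}$$

Further assumptions give bounded solutions whose shocks have viscous profiles.

**Theorem 3.**

*(a) Assume (E1)–(E3). Suppose $|F(V)-\lambda V|\to\infty$ as $V$ leaves every compact subset of $\Omega$, locally uniformly in $\lambda\in\mathbb R$. Then every pair of states has a Riemann solution with values in a compact subset of $\Omega$.*

*(b) Assume only (E1). Suppose that, for each eigenvalue $\lambda$ of $DF(U_*)$, of any multiplicity, $U_*$ is an isolated solution of $F(V)-F(U_*)=\lambda(V-U_*)$. Then for every neighbourhood $\mathcal N$ of $U_*$, all data sufficiently close to $U_*$ have a Riemann solution with values in $\mathcal N$.*

*(c) In (a) or (b), suppose also that for every $(\lambda,g)$ the solutions of $F(V)-\lambda V=g$ are isolated. Then the solution can be chosen to have one-sided limits everywhere. At each jump $y=\lambda$, the left state is joined to the right state by a finite chain of travelling waves of speed $\lambda$ of $U_t+F(U)_x=(D\eta(U))_{xx}$.*

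Finally, consider ideal MHD:
$$\begin{gathered}\rho_t+(\rho u)_x=0,\qquad(\rho u)_t+(\rho u^2+P)_x=0,\qquad(\rho w)_t+(\rho uw-hH)_x=0,\\ H_t+(uH-hw)_x=0,\qquad \mathcal E_t+(u\mathcal E+uP-hH\cdot w)_x=0.\end{gathered}\tag{4}$$
Here $w,H\in\mathbb R^2$ are the transverse velocity and magnetic field, $h$ is the constant normal field, and
$$P=p+\tfrac12|H|^2,\qquad \mathcal E=\rho\big(e+\tfrac12u^2+\tfrac12|w|^2\big)+\tfrac12|H|^2.$$
The equation of state is $s=S(v,e)$, with $v=1/\rho$ and $p=S_v/S_e$. We assume that $S$ is smooth on $(0,\infty)^2$, that $D^2S<0$ and $S_v,S_e>0$, and that $S\to-\infty$ at each boundary point of the quadrant. The polytropic gas $S=\log e+(\gamma-1)\log v$, $\gamma>1$, is an example.

**Theorem 4.** *For any $h$ and any two states with $\rho,e>0$, the Riemann problem for (4) has a self-similar weak solution satisfying $(\rho s)_t+(\rho us)_x\ge0$. It equals the data for large $|x/t|$, and all densities and fluxes are locally integrable. One has $\rho,e>0$ almost everywhere outside at most one vacuum interval of $x/t$. On that interval $\rho=\rho e=\rho s=p=0$ and $H$ is constant. For a polytropic gas, all densities and fluxes are bounded.*

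These are existence theorems. I do not claim uniqueness or bounded variation, and Theorem 1 alone does not assert boundedness. The shocks need not be of Lax type. In particular, intermediate MHD shocks are not excluded.

### 1.4 Method and credit

The scheme comes from LeFloch and Pascual-de-Zulueta [LP], who treat the genuinely nonlinear $2\times2$ relativistic Euler system. They confine a self-similar viscous profile to a cone. They obtain large-data bounds by integrating flux identities over two half-profiles, each starting from its own end state. They then continue a finite-dimensional shooting map from constant data.

Their junction, and the monotonicity that gives them compactness, are special to their system. Two new arguments replace these features. Lemma 5 stops the half-profiles at points chosen by a logarithmic pigeonhole argument. Proposition 8 shows that the limiting fluxes, which are always compact, determine the limiting state almost everywhere.

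Self-similar viscosity is due to Kalashnikov, Tupciev and Dafermos [D], relative entropy to Dafermos and DiPerna, and entropy variables to Godunov. Sever [S1] already combined an entropy estimate with degree theory. A related compactness problem for singularly perturbed gradient flows is studied in [AR, ARS], under hypotheses on the critical set. Proposition 8 needs no such hypothesis.

## 2. Viscous profiles

In Sections 2–4 we assume (E1) and (E2). Set
$$\eta(U|V)=\eta(U)-\eta(V)-D\eta(V)(U-V),\qquad q(U|V)=q(U)-q(V)-D\eta(V)\big(F(U)-F(V)\big).$$
Fix a compact convex set $\Sigma\subset\Omega$ containing the data.

By convexity, $\eta(\cdot|V)$ grows at least linearly, uniformly for $V\in\Sigma$. It differs from $\eta$ by an affine function. Hence there is $A\ge1$ such that
$$|U|+|\eta(U)|+\eta(U|V')\le A\big(1+\eta(U|V)\big)\qquad(U\in\Omega,\ V,V'\in\Sigma).\tag{5}$$
By (5) and (E2), the sets
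$$\mathcal C_M=\{U\in\Omega:\ \min_{V\in\Sigma}\eta(U|V)\le M\}$$
are compact. On compact sets, $q(U|V)=O(|U-V|^2)$ and $\eta(U|V)\ge c|U-V|^2$. So for some $c_0>0$,
$$|q(U|V)|\le c_0\,\eta(U|V)\qquad(U\in\mathcal C_1,\ V\in\Sigma).\tag{6}$$

A *viscosity matrix* is a smooth matrix field $B$ on $\Omega$ such that $g_U(\xi)=\xi\cdot D^2\eta(U)B(U)\xi$ is positive definite. It is *complete* if the Riemannian metric $g$ is complete.

Complete viscosity matrices always exist. If $g_0$ is any metric and $\varphi$ is a smooth proper function, then $\varphi$ is 1-Lipschitz for $(1+|d\varphi|_{g_0}^2)g_0$, so this metric is complete. Thus $B$ can be taken to be a positive function times the identity.

For $0<\varepsilon\le1$, a *profile* is a smooth $\Omega$-valued solution of
$$\varepsilon\big(B(U)U'\big)'=F(U)'-yU'.\tag{7}$$
Its dissipation, total flux and total entropy flux are
$$d=\varepsilon g_U(U'),\qquad G=F(U)-yU-\varepsilon BU',\qquad K=q(U)-y\eta(U)-\varepsilon D\eta(U)BU'.$$
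Equation (7) gives
$$G'=-U,\qquad K'=-\eta(U)-d.\tag{8}$$
We also have
$$|\varepsilon BU'|\le C_M\sqrt{\varepsilon d}\quad\text{wherever }U\in\mathcal C_M.\tag{9}$$

Define the smooth function
$$f(y,G,K;V)=K-q(V)+y\eta(V)-D\eta(V)\big(G-F(V)+yV\big),\tag{10}$$
and put $R(y,V)=f(y,G(y),K(y);V)$. For every $V\in\Omega$,
$$R(y,V)=q(U|V)-y\eta(U|V)-\varepsilon\big(D\eta(U)-D\eta(V)\big)BU',\qquad \partial_yR=-\eta(U|V)-d.\tag{11}$$
In particular, $R(y,V)=0$ when $V=U(y)$.

For a profile on $[-L,L]$ with end values $U_\pm=U(\pm L)$, let
$$\mathcal D=\int_{-L}^0\big(\eta(U|U_-)+d\big)\,dy+\int_0^L\big(\eta(U|U_+)+d\big)\,dy=R(0,U_+)-R(0,U_-).\tag{12}$$

**Lemma 5.** *There is $\mathcal D_0$, depending only on the system, $B$ and $\Sigma$, with the following property. If $U_\pm\in\Sigma$ and $\mathcal D\le L$, then $\mathcal D\le\mathcal D_0$.*

*Proof.* Assume $\mathcal D>0$. Put $\delta=1/(8A)$, $\Lambda=e^{1/\delta}$ and $k=\eta(U|U_+)+d$.

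The interval $[\delta\mathcal D/\Lambda,\delta\mathcal D]$ lies in $(0,L)$. The integral of $\delta\mathcal D/y$ over it equals $\mathcal D$, while that of $k$ is at most $\mathcal D$. So it contains a point $y_+$ with $y_+k(y_+)\le\delta\mathcal D$. At this point also $k(y_+)\le\Lambda$.

Thus $U(y_+)\in\mathcal C_\Lambda$, and (9) bounds $\varepsilon BU'(y_+)$. Integrate (11) with $V=U_-$ from $-L$ to $y_+$ and use (5):
$$\begin{aligned}\int_{-L}^{y_+}\big(\eta(U|U_-)+d\big)\,dy=-R(y_+,U_-)&\le C_1+y_+\eta(U(y_+)|U_-)\\&\le C_1+Ay_+\big(1+k(y_+)\big)\le C_1+\mathcal D/4.\end{aligned}$$
The constant $C_1$ is independent of $\varepsilon$, $L$ and the profile.

Symmetrically, there is $y_-<0$ with $\int_{y_-}^L(\eta(U|U_+)+d)\,dy\le C_1+\mathcal D/4$. The two integrals add up to at least $\mathcal D$. Hence $\mathcal D\le4C_1$. ∎

From now on fix $L=c_0+\mathcal D_0+2$.

**Proposition 6.** *Let $B$ be complete. For all $U_l,U_r\in\Sigma$ and $0<\varepsilon\le1$, there is a profile on $[-L,L]$ with $U(-L)=U_l$, $U(L)=U_r$ and $\mathcal D\le\mathcal D_0$.*

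*Proof.* Solve (7) with $U(-L)=U_l$ and $U'(-L)=z$. Let $\mathcal P\subset\mathbb R^n$ be the set of $z$ for which the solution exists on $[-L,L]$ and has $\mathcal D<\mathcal D_0+1$. This set is open and contains $0$. The endpoint map $\Phi(z)=U(L)$ is smooth on $\mathcal P$. Let $\mathcal Z$ be the preimage under $\Phi$ of the segment $[U_l,U_r]$.

*The set $\mathcal Z$ is compact.* By Lemma 5, $\mathcal D\le\mathcal D_0$ on $\mathcal Z$. The corresponding profiles have $g$-length at most $(2L\mathcal D_0/\varepsilon)^{1/2}$. By completeness they lie in one compact subset of $\Omega$.

The function $\pi=BU'$ is then bounded in $L^2$. It solves $\varepsilon\pi'=(DF-y)B^{-1}\pi$, a linear equation with bounded coefficients, so it is uniformly bounded. Hence every sequence in $\mathcal Z$ has a subsequence whose profiles converge in $C^1$. The limit is a profile with $\mathcal D\le\mathcal D_0$ and $U(L)\in[U_l,U_r]$, so its parameter lies in $\mathcal Z$.

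*Constant data.* If $\Phi(z)=U_l$, then $R(\pm L,U_l)=0$, and (11) forces $U\equiv U_l$. Thus $\Phi^{-1}(U_l)=\{0\}$.

An element of $\ker D\Phi(0)$ gives a solution of
$$\varepsilon B(U_l)\xi''=(DF(U_l)-y)\xi',\qquad \xi(\pm L)=0.$$
Multiply by $D^2\eta(U_l)\xi$ and integrate. Since $D^2\eta\,DF$ is symmetric by (E1), we get
$$-\varepsilon\int g_{U_l}(\xi')\,dy=\frac12\int\xi\cdot D^2\eta(U_l)\xi\,dy.$$
Hence $\xi=0$, and $D\Phi(0)$ is invertible.

*Continuation.* Choose a bounded open set $\mathcal O\supset\mathcal Z$ with $\overline{\mathcal O}\subset\mathcal P$. Then $\Phi(\partial\mathcal O)$ misses $[U_l,U_r]$. The Brouwer degree therefore satisfies $\deg(\Phi,\mathcal O,U_r)=\deg(\Phi,\mathcal O,U_l)=\pm1$, so $U_r$ is attained. ∎

## 3. Compactness

The next lemma is a version of Sard's theorem along a curve of parameters that need not be smooth. Its proof adapts the usual induction for Sard's theorem [M, §3].

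**Lemma 7.** *Let $f(c;V)$ be a real $C^\infty$ function on an open set $O\subset\mathbb R^N\times\mathbb R^n$. Let $c:I\to\mathbb R^N$ be any function on an open interval. Call $(y,V)$ bad if $c$ is differentiable at $y$, $(c(y),V)\in O$, and at this point*
$$f=0,\qquad D_Vf=0,\qquad D_cf\;c'(y)\ne0.$$
*Then the set of $y$ that belong to a bad pair has Lebesgue measure zero.*

*Proof.* We use induction on $n\ge0$. Call a bad pair *flat* if all $V$-derivatives of $f$ of order at most $n$ vanish at $(c(y),V)$. For $n=0$ every bad pair is flat.

*Flat pairs.* For a bad pair $(y,V)$, the function $\tilde y\mapsto f(c(\tilde y);V)$ vanishes at $y$ and has nonzero derivative there. So for some integer $k$,
$$|f(c(\tilde y);V)|\ge|\tilde y-y|/k\qquad\text{whenever }|\tilde y-y|<1/k.\tag{13}$$
Fix $k$, an interval $I'$ of length less than $1/k$, and a product of closed cubes $Q_1\times Q_2\subset O$. Consider the flat pairs satisfying (13) with $y\in I'$ and $(c(y),V)\in Q_1\times Q_2$. Countably many such classes cover all flat pairs.

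Let $(y,V)$ and $(\tilde y,\tilde V)$ lie in one class. Taylor's formula for $f(c(\tilde y);\cdot)$ at $\tilde V$ gives
$$|\tilde y-y|\le k\,|f(c(\tilde y);V)|\le C|V-\tilde V|^{n+1}.$$
Divide $Q_2$ into $O(r^{-n})$ cubes of side $r$. The values of $y$ associated with one cube form a set of diameter $O(r^{n+1})$. The values of $y$ in the class thus have outer measure $O(r)$. Let $r\to0$.

*Other pairs.* At a bad pair that is not flat, there are a multi-index $\alpha$ and an index $i$ with $\partial_V^\alpha f=0$ and $\partial_{V_i}\partial_V^\alpha f\ne0$. By the implicit function theorem, all such points of $O$ are covered by countably many smooth graphs $V_i=\gamma(c,\hat V)$ lying in $O$. Here $\hat V\in\mathbb R^{n-1}$ denotes the remaining coordinates.

Let $\hat f(c;\hat V)$ be the restriction of $f$ to one graph. At a bad pair on this graph, $D_Vf=0$. The chain rule gives $\hat f=0$, $D_{\hat V}\hat f=0$ and $D_c\hat f=D_cf$. So $(y,\hat V)$ is bad for $\hat f$, and the induction hypothesis applies. ∎

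**Proposition 8.** *Let $B$ be any viscosity matrix and $V_0\in\Sigma$. Let $U_j$ be profiles on a compact interval $I$, with $\varepsilon_j\to0$ and*
$$\int_I\big(\eta(U_j|V_0)+d_j\big)\,dy\le C.\tag{14}$$
*Along a subsequence, $U_j$ converges almost everywhere to an $\Omega$-valued function $U$. Moreover, $(G_j,K_j)$ converges boundedly and everywhere to a pair $(G,K)$ of bounded variation, and almost everywhere*
$$G=F(U)-yU,\qquad K=q(U)-y\eta(U),\qquad G'=-U.\tag{15}$$
*Here $G'$ is the pointwise derivative.*

*Proof.* **Step 1: the fluxes converge.** By (5), (8) and (14), the variations of $G_j$ and $K_j$ are uniformly bounded. At some point the integrand in (14) is at most $C/|I|$. There $G_j$ and $K_j$ are bounded by (9). So they are uniformly bounded on $I$. This bound uses only $\varepsilon_j\le1$.

Helly's theorem gives pointwise limits $G,K$ along a subsequence. By (11), the limit $R(y,V)=f(y,G(y),K(y);V)$ is nonincreasing in $y$ for every $V\in\Omega$.

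**Step 2: the fluxes determine the state.** Let
$$\Gamma(y)=\{V\in\Omega:\ F(V)-yV=G(y),\ \ q(V)-y\eta(V)=K(y)\}.$$
We claim that $\Gamma(y)\subset\{-G'(y)\}$ for almost every $y$.

At almost every $y$, both $G$ and $K$ are differentiable. At such a point, monotonicity gives
$$\ell_y(V):=\partial_yR(y,V)=K'(y)+\eta(V)-D\eta(V)\big(G'(y)+V\big)\le0\qquad\text{for all }V\in\Omega.$$
From (10) and (E1),
$$D_Vf=-D^2\eta(V)\big(G-F(V)+yV\big).$$
So $f=0$ and $D_Vf=0$ whenever $V\in\Gamma(y)$. Apply Lemma 7 with $c(y)=(y,G(y),K(y))$. It shows that, for almost every $y$, the function $\ell_y$ vanishes at every $V\in\Gamma(y)$.

Each such $V$ is therefore a maximum point of $\ell_y$ on the open set $\Omega$. Hence
$$0=D\ell_y(V)=-D^2\eta(V)\big(G'(y)+V\big),$$
which proves the claim.

**Step 3: the states converge.** By (14), $\varepsilon_jd_j\to0$ almost everywhere along a subsequence. By (9), for almost every $y$ all cluster points of $U_j(y)$ in $\Omega$ then belong to $\Gamma(y)$.

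Fatou's lemma gives $\liminf_j\eta(U_j(y)|V_0)<\infty$ almost everywhere, so such a cluster point exists. By Step 2 it is unique and equals $U(y):=-G'(y)$. This proves (15).

For each $M$, it follows that $|U_j-U|\,\mathbf 1_{\{U_j\in\mathcal C_M\}}\to0$ almost everywhere. The set $\{U_j\notin\mathcal C_M\}$ has measure at most $C/M$. So $U_j\to U$ in measure, and almost everywhere along a further subsequence. ∎

## 4. Proof of Theorems 1 and 2

Choose a complete $B$ and a sequence $\varepsilon_j\to0$. The profiles of Proposition 6 satisfy (14) on $[-L,L]$, by (5). Let $U,G,K$ be the limits given by Proposition 8.

By Fatou's lemma and (5), $U$ and $\eta(U)$ are integrable. Then so are $F(U)=G+yU$ and $q(U)=K+y\eta(U)$.

**End states.** By (11), $R_j(y,U_r)\ge\int_y^L\eta(U_j|U_r)$. Hence for almost every $y$,
$$\int_y^L\eta(U|U_r)\le q(U(y)|U_r)-y\,\eta(U(y)|U_r).\tag{16}$$
The interval $(c_0,L-1)$ has length $\mathcal D_0+1$, while $\int_0^L\eta(U|U_r)\le\mathcal D_0$. So it contains a point $y_0$ where (16) holds and $\eta(U(y_0)|U_r)\le1$. By (6), the right side of (16) is nonpositive at $y_0$. Thus $U=U_r$ almost everywhere on $(y_0,L)$.

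Symmetrically, $U=U_l$ on $(-L,y_0')$ for some $y_0'>-L+1$. Extend $U$ by these constants, and extend $G,K$ by (15). Then $U$ is a fan.

**Conservation.** By (15), the absolutely continuous part of the distributional derivative of $G$ is $-U$. Call its singular part $-m$. This gives the first relation in (3). Since $U_j=-G_j'$, we also have
$$U_j\to U+m\quad\text{in distributions on }(-L,L).\tag{17}$$

**Entropy.** By (11) and Fatou's lemma, $R(y,V)+\int_0^y\eta(U|V)$ is nonincreasing. By (10), its distributional derivative is $K'+\eta(U)+D\eta(V)m$. This proves Theorem 2.

Under (E3), the bound on $\int\eta(U_j)$ makes the sequence $U_j$ uniformly integrable. Then $U_j\to U$ in $L^1$, and (17) gives $m=0$. This proves Theorem 1. ∎

## 5. Proof of Theorem 3

Under (E1)–(E3), the function $\eta(U)-W\cdot U$ has compact sublevel sets for each $W\in\mathbb R^n$. Hence $U\mapsto W=D\eta(U)$ is a diffeomorphism of $\Omega$ onto $\mathbb R^n$. We use $W$ as a coordinate on the state space. The potentials $\phi=W\cdot U-\eta$ and $\psi=W\cdot F-q$ satisfy $\nabla_W\phi=U$ and $\nabla_W\psi=F$.

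Choose $B=D^2\eta$. Then $g=|dW|^2$ is complete, and
$$\varepsilon W'=F(U)-yU-G,\qquad d=|W'|\,|F(U)-yU-G|.\tag{18}$$

**(a)** The $G_j$ are uniformly bounded. So there is $r_0>|D\eta(U_l)|$ such that the last factor in (18) is at least $1$ wherever $|W_j|\ge r_0$. Since $\int d_j\le\mathcal D_0$, we obtain $|W_j|\le r_0+\mathcal D_0$.

**(b)** We first extend the system. Let $Q$ be the quadratic Taylor polynomial of $\eta$ at $U_*$, and let $\chi$ be a smooth cutoff equal to $1$ near $0$. For small $\sigma$, the function
$$Q+\chi\big((U-U_*)/\sigma\big)(\eta-Q)$$
is uniformly convex on $\mathbb R^n$. Take it as the new entropy. Extend $\psi$ smoothly to $\mathbb R^n$ from a neighbourhood of $W_*=D\eta(U_*)$, and set $F=\nabla_W\psi$ and $q=W\cdot F-\psi$.

The new system satisfies (E1)–(E3) and agrees with the old one near $U_*$. Let $\Sigma$ be a closed ball about $U_*$. It suffices to show that profiles with $\mathcal D\le\mathcal D_0$ tend uniformly to $U_*$ when their end values do.

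Suppose not. Then there are such profiles, and points $y_j\to\lambda$, with $|W_j(y_j)-W_*|\ge r>0$. The fluxes $G_j,K_j$ are uniformly bounded, so (10) and (12) give $\mathcal D_j\to0$. Hence $U_j\to U_*$ and $\varepsilon_jW_j'\to0$ in $L^2$.

The function $G_j-F(U_*)+yU_*$ therefore tends to zero in measure. By (8) its derivative tends to zero in $L^1$, so it tends to zero uniformly. There are also points $\tilde y_j\to\lambda$ with $W_j(\tilde y_j)\to W_*$.

The state $U_*$ is an isolated zero of $F(V)-F(U_*)-\lambda(V-U_*)$. This holds by hypothesis if $\lambda$ is an eigenvalue, and by the inverse function theorem otherwise. So this expression is bounded away from zero on some shell $r_1\le|W-W_*|\le2r_1$ with $2r_1<r$.

The profile crosses this shell between $\tilde y_j$ and $y_j$. By (18), $\liminf\int d_j>0$. This contradicts $\mathcal D_j\to0$.

**(c)** We use the usual argument for broken gradient trajectories; compare [Tz, AR]. In both cases the profiles lie in a compact set $\mathcal C$ on which the system is the original one. So $G_j\to G$ uniformly, and $G$ is continuous.

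Fix $\lambda\in(-L,L)$ and put
$$\Pi(W)=\psi(W)-\lambda\phi(W)-G(\lambda)\cdot W.$$
The travelling-wave equation is $\dot W=\nabla\Pi(W)$. Its set $\mathcal Q$ of equilibria in $\mathcal C$ is finite.

*Claim.* Suppose that, along a subsequence, $a_j\le b_j$ tend to $\lambda$, $W_j(a_j)\to W^a$ and $W_j(b_j)\to W^b$, where $W^a\ne W^b$ lie in $\mathcal Q$. Then a finite chain of heteroclinic orbits leads from $W^a$ to $W^b$. In particular $\Pi(W^b)>\Pi(W^a)$.

To prove this, take $r$ less than half the minimal distance between points of $\mathcal Q$. Let $t_j\in(a_j,b_j)$ be the first point after $a_j$ with $|W_j-W^a|=r$. By (18), a subsequence of $W_j(t_j+\varepsilon_j\tau)$ converges locally uniformly to a nonconstant orbit $Z(\tau)$, $\tau\in\mathbb R$, lying in $\mathcal C$.

This orbit cannot meet an equilibrium at a finite time. So $(t_j-a_j)/\varepsilon_j$ and $(b_j-t_j)/\varepsilon_j$ tend to infinity. In particular $|Z-W^a|\le r$ for $\tau\le0$.

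A bounded gradient orbit converges at both ends when its possible limit equilibria are finite in number. Thus $Z(-\infty)=W^a$ and $Z(+\infty)=W^1\in\mathcal Q$, with $\Pi(W^1)>\Pi(W^a)$. A diagonal choice gives $a_j^1\in[t_j,b_j]$ with $W_j(a_j^1)\to W^1$.

If $W^1\ne W^b$, repeat the argument from $a_j^1$. Since $\Pi$ increases and $\mathcal Q$ is finite, the process stops, and it can stop only at $W^b$. This proves the claim.

Now restrict $y$ to the set of full measure where $U_j(y)\to U(y)$ and (15) holds. Every cluster value of $W(y)$ as $y\to\lambda$ lies in $\mathcal Q$. If there were two distinct cluster values from the same side, diagonal sequences would satisfy the claim in both orders, which is impossible. So both one-sided limits exist. Applying the claim to them gives the chain. Redefining $U$ on a null set by its right limits completes the proof. ∎

### Two applications

**Polynomial symmetric systems.** Let $F=\nabla\psi$, where $\psi$ is a polynomial of degree at least three whose leading form has no nonzero complex critical point. Then $|F(V)-\lambda V|\to\infty$ on $\mathbb C^n$, locally uniformly in $\lambda$. Its level sets $\{F(V)-\lambda V=g\}$ are compact affine varieties, hence finite. So (a) and (c) apply. This covers generic symmetric quadratic fluxes in every dimension.

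**Elasticity.** Plane waves with normal $N$ in a hyperelastic solid with stored energy $\mathcal W$ satisfy
$$w_t=u_x,\qquad u_t=(De(w))_x,\qquad e(w)=\mathcal W(F_0+w\otimes N).$$
The domain $\det(F_0+w\otimes N)>0$ is a half-space, and strong ellipticity gives $D^2e>0$. Suppose $\mathcal W$ is smooth, superlinear, and tends to $+\infty$ as the determinant tends to zero. Then $\eta=\frac12|u|^2+e(w)$ satisfies (E1)–(E3). So every Riemann problem is solvable, with no assumption of isotropy.

If moreover $e(w)/|w|^2\to\infty$, then (a) applies. Indeed, if $F(U)-\lambda U$ and $\lambda$ are bounded, then $De(w)=\lambda^2w+O(1)$. Convexity gives $e(w)\le C(1+|w|^2)$, which confines $w$, and then $u$, to a compact set.

## 6. Proof of Theorem 4

We solve the problem in Lagrangian coordinates, show that $m$ can only represent a vacuum, and transform back. The idea of representing vacuum by a singular part of $v$ is that of Wagner [W].

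### Step 1. The Lagrangian system

Put $b=vH$, $E=v\mathcal E$ and
$$U=(v,u,w,b,E),\qquad F=(-u,\ P,\ -hH,\ -hw,\ uP-hH\cdot w).$$
The function $e=E-\frac12(u^2+|w|^2)-|b|^2/(2v)$ is concave, so $\Omega=\{v>0,\ e>0\}$ is convex. We have
$$ds=S_e\,(dE-u\,du-w\cdot dw-H\cdot db+P\,dv).$$
It follows that $\eta=-s$, $q=0$ is an entropy pair. Its Hessian is
$$D^2\eta=-D^2S(dv,de)+S_e\big(du^2+|dw|^2+v|dH|^2\big)>0.\tag{19}$$
As $U$ tends to a point of $\partial\Omega$, the pair $(v,e)$ stays bounded and approaches the boundary of the quadrant. So (E2) holds.

Choose a smooth $\beta(v,e)>0$ such that $-\beta D^2S$ is complete on the quadrant, and take $B=\beta I$. By (19), a bound on the $g$-length of a curve starting at a given point confines $(v,e)$ to a compact set, and then bounds $(u,w,H)$. So $B$ is complete.

Let $U_j,U,G,K,m$ be as in Section 4. Subscripts on $G$ and $m$ denote components.

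### Step 2. The measure $m$ is supported at $y=0$

Fix $a\in(0,1)$ such that $U_j(a)$ converges. We show that $U_j$ is bounded on $[a,L-1]$ uniformly for large $j$. We drop the index $j$.

In the variable $\tau=\int_a^y(\varepsilon\beta)^{-1}$, the definition of $G$ reads $\dot U+yU=F(U)-G$. Let $T\varphi$ denote the solution of $\dot z+yz=\varphi$ with $z(0)=0$. The operator $T$ preserves positivity, and $T1\le1/a$. Since $G$ and $U(a)$ are bounded,
$$U=TF(U)+O(1).$$
In particular,
$$u=TP+O(1),\qquad 0<v=-T^2P+O(1).$$
As $P>0$, both $v$ and $T^2P$ are bounded.

The function $z=TP\ge0$ satisfies $\dot z\ge-Lz$. Therefore
$$(Tz)(\tau+1)\ge\int_0^1e^{-L(1-\sigma)}z(\tau+\sigma)\,d\sigma\ge e^{-L}z(\tau).$$
By Fatou's lemma, the $\tau$-length of $[L-1,L]$ tends to infinity with $j$. So this inequality applies at every point of $[a,L-1]$. Hence $TP$ is bounded there, and so is $u$.

Since $|H|\le1+P$, we then obtain bounds successively for
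$$w=-hTH+O(1),\qquad b=-hTw+O(1),\qquad E=T(uP-hH\cdot w)+O(1).$$
By (17), $m=0$ on $(a,L-1)$. The number $a$ can be arbitrarily small, and the limit $U$ is constant beyond $y_0<L-1$. So $m=0$ on $(0,\infty)$. The symmetry $(y,u,w)\mapsto(-y,-u,-w)$ gives the same on $(-\infty,0)$.

We now identify $m$ with the vector $G(0-)-G(0+)$. The function $G$ is locally absolutely continuous on each half-line, up to $0$.

### Step 3. The form of the atom

Since $E_j$ is bounded in $L^1$, the functions $u_j,w_j$ are bounded in $L^2$. So $m_u=0$ and $m_w=0$.

For every $Z\in\mathbb R^2$ we have $E_j\ge|b_j|^2/(2v_j)\ge Z\cdot b_j-\frac12|Z|^2v_j$. Passing to the limit by (17) and taking the atom at $0$ gives
$$m_v\ge0,\qquad m_E\ge Z\cdot m_b-\tfrac12|Z|^2m_v.\tag{20}$$

Since $U$ and $s$ are integrable, there are sequences $y\to0\pm$, on which (15) holds, with $yU\to0$ and $ys\to0$. Along them $F(U)\to G(0\pm)$. As $K=ys$, we also get $K(0\pm)=0$.

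Along these sequences $u\to u^\pm$. Since $m_u=0$, the total pressure $P$ tends to the same limit $P_*$ on both sides. If $h\ne0$, then also $w\to w^\pm$, and $H$ tends to a common limit $H_*$ because $m_w=0$. If $h=0$, set $H_*=0$ and $w^\pm=0$.

In both cases $p_*:=P_*-\frac12|H_*|^2\ge0$, and
$$m_v=u^+-u^-,\qquad m_b=h(w^+-w^-),\qquad m_E=-P_*m_v+H_*\cdot m_b.$$
Insert $Z=H_*+\zeta$ in (20):
$$-p_*m_v\ge\zeta\cdot(m_b-m_vH_*)-\tfrac12|\zeta|^2m_v\qquad\text{for all }\zeta\in\mathbb R^2.$$
Taking first $\zeta=0$ and then $\zeta$ small, we obtain
$$p_*m_v=0,\qquad m_b=m_vH_*,\qquad m_E=\tfrac12m_v|H_*|^2.\tag{21}$$
In particular, $m=0$ if $m_v=0$.

### Step 4. Eulerian coordinates

For $y\ne0$, let $X(y)=-G_v(y)$. Almost everywhere, $X=u+yv$ and $X'=v>0$. So $X$ maps $\mathbb R\setminus\{0\}$ increasingly onto the complement of $J=[u^-,u^+]$. It carries the measure $v\,dy$ to Lebesgue measure $d\xi$. Let $Y$ be its inverse, extended by $0$ on $J$.

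For $\xi=x/t\notin J$, define the physical state to be $U(Y(\xi))$. Then $dy=\rho\,d\xi$ and $\rho(u-\xi)=-Y$. For the five laws in (4), the quantities "flux minus $\xi$ times density" are therefore
$$-Y,\qquad G_u(Y),\qquad G_w(Y),\qquad G_b(Y),\qquad G_E(Y).\tag{22}$$
By the change of variables, each is locally absolutely continuous up to the endpoints of $J$. Its derivative is minus the corresponding density.

If $m_v>0$, define on $J$
$$\rho=\rho e=\rho s=p=0,\qquad u=\xi,\qquad H=H_*,$$
and let $w$ interpolate affinely between $w^-$ and $w^+$. By (21), $hw'=H_*$ and $P_*=\frac12|H_*|^2$. On $J$, the five quantities "flux minus $\xi$ times density" are
$$0,\qquad\tfrac12|H_*|^2,\qquad-hH_*,\qquad-hw,\qquad\tfrac12\xi|H_*|^2-hH_*\cdot w.$$
Their derivatives are $0,\,0,\,0,\,-H_*,\,-\frac12|H_*|^2$, which are again minus the densities. By Step 3 they match (22) at $\xi=u^\pm$.

If $m_v=0$, then $m=0$ and (22) is already continuous. In both cases the self-similar form of (4) holds in distributions on $\mathbb R$.

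By (3), $K'\le s$ away from $0$. Since $K(0\pm)=0$, the function $K(y)-\int_0^ys$ has a nonincreasing representative on $\mathbb R$ that vanishes at $0$. Compose it with the nondecreasing function $Y$, and use $\rho s(u-\xi)=-K(Y)$. This gives
$$\big(\rho s(u-\xi)\big)'+\rho s\ge0,$$
which is the entropy inequality.

### Step 5. Bounds for a polytropic gas

On $[-L,L]$, the function $P+y^2v=G_u-yG_v$ is bounded. Hence $p$, $H$ and $\rho(u-\xi)^2=y^2v$ are bounded there.

The inequality $(ys)'\le s$ gives $ys'\le0$ for $y\ne0$, so $s\ge\min(s_l,s_r)$. Since $p=(\gamma-1)\rho^\gamma\exp s$ is bounded, $\rho$, $\rho e$ and $\rho s$ are bounded.

If $h\ne0$, the identity $hw=-G_b-yvH$ bounds $\rho|w|^2$. If $h=0$, then $(yw)'=w$, so $w$ is constant on each half-line.

Thus all densities are bounded. By (22), and the corresponding identity for the entropy, so are the fluxes. ∎

## References

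- [AR] V. Agostiniani, R. Rossi, *Singular vanishing-viscosity limits of gradient flows: the finite-dimensional case*, arXiv:1611.08105.
- [ARS] V. Agostiniani, R. Rossi, G. Savaré, *Singularly perturbed gradient flows and evolution of critical points in infinite dimensions*, arXiv:2603.17458.
- [BB] S. Bianchini, A. Bressan, *Vanishing viscosity solutions of nonlinear hyperbolic systems*, Ann. of Math. 161 (2005).
- [D] C. M. Dafermos, *Solution of the Riemann problem for a class of hyperbolic systems of conservation laws by the viscosity method*, Arch. Rational Mech. Anal. 52 (1973), 1–9.
- [DD] C. M. Dafermos, R. J. DiPerna, *The Riemann problem for certain classes of hyperbolic systems of conservation laws*, J. Differential Equations 20 (1976), 90–114.
- [Go] V. V. Gogosov, *Resolution of an arbitrary discontinuity in magnetohydrodynamics*, J. Appl. Math. Mech. 25 (1961).
- [IMPT] E. Isaacson, D. Marchesin, B. Plohr, B. Temple, *The Riemann problem near a hyperbolic singularity: the classification of solutions of quadratic Riemann problems I*, SIAM J. Appl. Math. 48 (1988).
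- [KK] B. L. Keyfitz, H. C. Kranzer, *A system of non-strictly hyperbolic conservation laws arising in elasticity theory*, Arch. Rational Mech. Anal. 72 (1980).
- [La] P. D. Lax, *Hyperbolic systems of conservation laws II*, Comm. Pure Appl. Math. 10 (1957).
- [Li] T.-P. Liu, *The Riemann problem for general systems of conservation laws*, J. Differential Equations 18 (1975).
- [LP] P. G. LeFloch, I. Pascual-de-Zulueta, *The Riemann problem for a Lorentz-invariant model of viscous relativistic fluids*, arXiv:2611.38631.
- [M] J. Milnor, *Topology from the Differentiable Viewpoint*, University Press of Virginia, 1965.
- [PSM] B. J. Plohr, S. Schecter, D. Marchesin, *When do Riemann solutions consist of rarefactions, jumps, and constants?*, arXiv:2605.21881.
- [S1] M. Sever, *Existence in the large for Riemann problems for systems of conservation laws*, Trans. Amer. Math. Soc. 292 (1985), 375–381.
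- [S2] M. Sever, *A class of hyperbolic systems of conservation laws satisfying weaker conditions than genuine nonlinearity*, J. Differential Equations 73 (1988), 1–29.
- [SS] D. G. Schaeffer, M. Shearer, *Riemann problems for nonstrictly hyperbolic 2×2 systems of conservation laws*, Trans. Amer. Math. Soc. 304 (1987).
- [To] M. Torrilhon, *Exact solver and uniqueness conditions for Riemann problems of ideal magnetohydrodynamics*, research report, ETH Zürich, 2002.
- [TY] K. Takahashi, S. Yamada, *Exact Riemann solver for ideal magnetohydrodynamics that can handle all types of intermediate shocks and switch-on/off waves*, arXiv:1310.2330.
- [Tz] A. E. Tzavaras, *Wave interactions and variation estimates for self-similar zero-viscosity limits in systems of conservation laws*, Arch. Rational Mech. Anal. 135 (1996).
- [W] D. H. Wagner, *Equivalence of the Euler and Lagrangian equations of gas dynamics for weak solutions*, J. Differential Equations 68 (1987).
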